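\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\ve}{\varepsilon}
\newcommand{\II}{\mathrm{II}}
\newcommand{\PV}{\mathrm{PV}\!}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcD}{\mathcal{D}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcI}{\mathcal{I}}
\newcommand{\mcS}{\mathcal{S}}
\newcommand{\mcV}{\mathcal{V}}
\newcommand{\mcW}{\mathcal{W}}
\DeclareMathOperator{\vdiv}{div}
\DeclareMathOperator{\dist}{dist}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Singularities for the two-phase Stokes flow]{Finite-time singularities for the two-phase quasistationary Stokes flow with equal viscosities}
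\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The quasistationary Stokes flow in $\mathbb{R}^3$ of two immiscible fluids with the same viscosity, driven only by the tension of their interface, is shown to develop singularities in finite time. The initial interfaces are smooth, connected, and flat outside an arbitrarily small ball. They consist of a plane and a sphere joined along the equator by many Scherk handles. The fluids drain through the handles, the sphere shrinks to a point at a linear rate, and the curvature blows up like the inverse of the remaining time. At the singular time all handles disappear and the interface becomes a Lipschitz graph. The singularity is stable under symmetric perturbations.
\end{abstract}

\maketitle

\section{Introduction}

We study two immiscible incompressible fluids which fill $\RR^3$, have the same viscosity, and are set in motion by surface tension alone. In the quasistationary regime they obey the system
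\begin{subequations}\label{STOKES}
\begin{equation}
\left.
\begin{array}{rcll}
\mu\Delta v-\nabla q&=&0&\text{in }\Omega^\pm(t),\\
\vdiv v&=&0&\text{in }\Omega^\pm(t),\\{}
[v]&=&0&\text{on }\Gamma(t),\\{}
[T_\mu(v,q)]\nu&=&\sigma H\nu&\text{on }\Gamma(t),\\
v(x)&\to&0&\text{for }|x|\to\infty,\\
V_n&=&v\cdot\nu&\text{on }\Gamma(t)
\end{array}\right\}
\end{equation}
for $t>0$, together with
\begin{equation}
\Gamma(0)=\Gamma_0.
\end{equation}
\end{subequations}
The interface $\Gamma(t)$ is a connected embedded surface, asymptotic to the plane $\{x_3=0\}$, which need not be a graph. It separates the lower fluid $\Omega^-(t)$ from the upper fluid $\Omega^+(t)$. Its unit normal $\nu$ points into $\Omega^+(t)$, its second fundamental form is $\II=\nabla\nu$, its mean curvature is $H=\operatorname{tr}\II$, and $V_n$ is its normal velocity. The viscosity $\mu$ and the surface tension coefficient $\sigma$ are positive constants, $T_\mu(v,q)=-qI+\mu(\nabla v+\nabla v^\top)$, and $[\,\cdot\,]$ is the trace from $\Omega^+$ minus the trace from $\Omega^-$.

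Short-time existence and the dynamics near equilibria are well understood for such flows. We refer to \cite{GP97} for a single drop and to \cite{PS16} for two fluids in a bounded container. The planar version of \eqref{STOKES} was solved locally in time by Matioc and Prokert \cite{MP21}. B\"ohme and Matioc \cite{BM25} treated horizontally periodic planar graphs with gravity. They obtained well-posedness in all subcritical Sobolev spaces, the stability properties of flat interfaces, and a criterion for global existence; see \cite{BM25b} for unequal viscosities. These works leave open whether a smooth interface can become singular.

When gravity replaces surface tension, planar interfaces between fluids of equal viscosity stay regular for all time \cite{GGS24}, although their length or curvature may grow without bound \cite{GGHSY26}. With surface tension and in three dimensions, singularities are expected. Experiments, simulations, and formal asymptotics describe the pinch-off of a thread inside a second viscous fluid \cite{LS98,CBEN99}. The rigorous results closest to this question concern a single viscous fluid whose boundary touches itself while its curvature stays bounded, see \cite{CCFGG19,CS19} and, with surface tension, \cite{GG26}. They rely on the absence of a second fluid in the closing gap. We know of no proof in the literature that a solution to \eqref{STOKES} breaks down.

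We give such a proof, by a mechanism different from the pinch-off of a thread. For a surface $S$ with normal $\nu$ we write $S_f:=\{x+f(x)\nu(x):x\in S\}$. Let $G_N\subset O(3)$ be the group generated by the half-turn about the $x_1$-axis and the reflection in the vertical plane which forms the angle $\pi/(2N)$ with that axis. Every smooth interface that is flat outside a ball generates a unique maximal solution on an interval $[0,T_+)$, see Proposition~\ref{P:LWP}.

\begin{Theorem}\label{T:main}
Let $\mu,\sigma>0$ and let $N$ be a sufficiently large integer. There are $\ve_N>0$ and a smooth, connected, $G_N$-invariant surface $\Sigma$ of genus $N-1$, equal to $\{x_3=0\}$ outside $B_{2N}$, with the following property. Let $\Gamma_0=\Sigma_{f_0}$ be $G_N$-invariant, where $f_0\in C_c^\infty(\Sigma)$ and $\|(1+|x|^2)f_0\|_{C^3}\le\ve_N$. Then the maximal solution to \eqref{STOKES} satisfies:
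\begin{enumerate}[label=\textup{(\roman*)}]
\item \textup{(Blow-up)} $T_+\le C\mu N^3/\sigma$ with an absolute constant $C$. The surfaces $\Gamma(t)$ are of class $C^2$ and
\[
\frac{C_N^{-1}}{T_+-t}\le\max_{\Gamma(t)}|\II|\le\frac{C_N}{T_+-t},\qquad 0\le t<T_+.
\]
\item \textup{(Collapse)} $\Gamma(t)=\lambda(t)\Sigma_{f(t)}$, where $|\nabla f(t)|\le N^{-1/20}$ and
\[
C_N^{-1}(T_+-t)\le\lambda(t)\le C_N(T_+-t).
\]
\item \textup{(Change of topology)} As $t\to T_+$, the surfaces $\Gamma(t)$ converge to the graph of a function on $\RR^2$ with Lipschitz constant at most $N^{-12}$. The convergence holds in the Hausdorff distance, and in $C^2$ locally away from the origin.
\end{enumerate}
The constant $C_N$ depends only on $N$, $\mu$, and $\sigma$.
\end{Theorem}

If $\Gamma(t)$ is a solution, then so is $\kappa\Gamma(t/\kappa)$ for $\kappa>0$. Hence singularities occur arbitrarily close to the flat equilibrium, if closeness is measured by distance and energy.

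\begin{Corollary}\label{C:small}
For each $\ve>0$ there is a smooth connected interface which equals $\{x_3=0\}$ outside $B_\ve$, whose area exceeds that of the plane by less than $\ve$, and whose curvature blows up before time $\ve$.
\end{Corollary}

The surface $\Sigma$ arises from the plane and the sphere of radius $N$ by replacing a neighborhood of their intersection with $N$ periods of Scherk's singly periodic minimal surface. The upper half of the ball then belongs to the lower fluid and communicates with it through $N$ openings of unit width. The same holds for the lower half and the upper fluid. The Laplace pressure pushes both fluids out of the ball. Since the openings are narrow, this leak is much slower than capillary relaxation, and the interface keeps its shape while it shrinks. The openings shrink with it, so the speed of the collapse does not decrease.

This geometry is borrowed from mean curvature flow. Self-shrinkers of this form were predicted by Ilmanen \cite{Il95} and constructed by Kapouleas, Kleene, and M{\o}ller \cite{KKM18} and by Nguyen \cite{Ng14}, following the desingularization method of \cite{Ka97}; see also \cite{BNS21}. For \eqref{STOKES} a sphere is at rest, and the motion comes entirely from the leak. We do not construct a self-similar solution. Instead we trap the interface near the dilates of $\Sigma$ by a scale invariant isoperimetric quotient, and we bound the dissipation from below on the trapping region.

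The equality of the viscosities is used twice: it gives an explicit formula for the velocity, and it makes the half-turn, which exchanges the fluids, a symmetry. We do not prove stability under perturbations that break the symmetry. The theorem also does not cover bounded drops, periodic interfaces, gravity, or the planar problem.

Outline: In Section~\ref{S:2} we construct $\Sigma$ and estimate the energy and the dissipation of nearby interfaces. In Section~\ref{S:3} we show that the solution stays near the dilates of $\Sigma$, and we prove the main results in Section~\ref{S:35}. Appendix~\ref{S:A} contains the local theory.

\section{The fixed time problem}\label{S:2}

After rescaling time we may take $\mu=\sigma=1$. Unless stated otherwise, $c$ and $C$ are positive constants independent of $N$, the relation $a\asymp b$ means $cb\le a\le Cb$, and $N$ is large. We write $x=(x',x_3)$. We fix an even function $\chi\in C_c^\infty((-2,2),[0,1])$ with $\chi=1$ on $[-1,1]$, and set
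\[
K:=N^{1/200},\qquad \delta:=K^{-2}=N^{-1/100}.
\]

\subsection{The velocity field}
The stationary equations in \eqref{STOKES} say that $v$ is solenoidal and that $-\Delta v+\nabla q$ is the measure $-H\nu\rd S$ on $\Gamma$. For solenoidal test fields $w$ we have $\int_\Gamma Hw\cdot\nu=-\int_\Gamma\nu\cdot(\nabla w)\nu$. Inserting the columns of the Stokeslet $(8\pi)^{-1}(|x|^{-1}I+|x|^{-3}x\otimes x)$ turns the classical single layer representation \cite{RA78} into
\begin{equation}\label{vel}
v_\Gamma(x)=-\frac1{8\pi}\PV\int_\Gamma\frac{x-y}{|x-y|^3}\Big(1-3\frac{((x-y)\cdot\nu(y))^2}{|x-y|^2}\Big)\rd S(y).
\end{equation}
The principal value is taken at $y=x$ and at infinity. The field vanishes if $\Gamma$ is a plane. For the surfaces of Section~\ref{S:31} it is continuous and tends to zero at infinity, and by Liouville's theorem it is the only such solution. It does not depend on the orientation of $\Gamma$.

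We write $v_P$ for the integral over a part $P\subset\Gamma$. If $P$ is the graph of a function $h$ with small Lipschitz constant $L$ and $x=(x',h(x'))$, then
\begin{equation}\label{graph}
v_P(x)\cdot(-\nabla h(x'),1)=-\frac1{8\pi}\int\frac{h(x')-h(y')-\nabla h(x')\cdot(x'-y')}{|x'-y'|^3}\,k(x',y')\rd y'.
\end{equation}
Here $k=1+O(L^2)$ is an analytic function of the difference quotient of $h$, of $\nabla h(y')$, and of the direction of $x'-y'$. If $\Gamma$ has \emph{quadratic area growth}, that is $|\Gamma\cap B_r(y)|\le Cr^2$ for all $y$ and $r$, then summation over dyadic shells gives
\begin{equation}\label{far}
|\nabla^jv_P(x)|\le C_j\dist(x,P)^{-j},\qquad j\ge1.
\end{equation}
If $P$ is $G_N$-invariant, then $v_P(gx)=gv_P(x)$ for $g\in G_N$. In particular $v_P(0)=0$.

Finally, let $\Gamma$ be of class $C^2$ and flat outside a ball. Then $v_\Gamma$ belongs to the space $\dot H^1$ of $L^6$-fields with square integrable gradient. We call $\mcD(\Gamma):=\|\nabla v_\Gamma\|_2^2$ the dissipation, and we have
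\begin{equation}\label{weak}
\int_\Gamma Hw\cdot\nu\rd S=-\int_{\RR^3}\nabla v_\Gamma:\nabla w\rd x\qquad\text{for all solenoidal }w\in\dot H^1.
\end{equation}

\subsection{The surface $\Sigma$}
Let $\varphi$ and $\vartheta$ denote latitude and longitude, and put
\[
s_1:=|x|-N,\qquad s_2:=N\varphi,\qquad s_3:=N\vartheta.
\]
Scherk's minimal surface is $\mcS:=\{s\in\RR^3:\sinh s_1\sinh s_2=\sin s_3\}$. We define
\[
F:=\sinh s_1\sinh s_2-\chi(s_1/\sqrt N)\chi(s_2/\sqrt N)\sin s_3,\qquad \Sigma:=\{F=0\}\cup\{0\},
\]
the lower fluid being $\{F<0\}$. The generators of $G_N$ act by $(s_2,s_3)\mapsto(-s_2,-s_3)$ and $s_3\mapsto\pi-s_3$. Thus $F\circ g=\epsilon(g)F$ with $\epsilon(g):=ge_3\cdot e_3=\pm1$. The group contains the map
\begin{equation}\label{rotref}
(s_2,s_3)\mapsto(-s_2,s_3+\pi),
\end{equation}
whose square is the rotation by $2\pi/N$. It also contains the half-turns about the rays $\{s_2=0,\ s_3\in\pi\mathbb Z\}$, which lie in $\Sigma$. A function $f$ on $\Sigma$ is called \emph{symmetric} if $f\circ g=\epsilon(g)f$ for all $g\in G_N$. For small $f$ this means that $\Sigma_f$ is $G_N$-invariant. Symmetric functions vanish on the rays.

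Let $\rho(x)$ be $1$ plus the distance from $x$ to the circle $\{s_1=s_2=0\}$. We call $\{\rho\le10\}$ the \emph{core}; its volume is $O(N)$. Outside the core, $\Sigma$ consists of two spherical and two planar sheets.

Fix a smooth, odd, nondecreasing function $\phi$ of $s_2$ with $\phi=0$ on $[0,1]$ and $\phi=1$ on $[2,\infty)$, and let $\psi:=\operatorname{sign}(s_2)\phi'(s_2)$. As functions of $x$, both are homogeneous of degree zero. For an interface $\Gamma$ we put
\begin{gather*}
\mcV(\Gamma):=\int_{\RR^3}\big(\mathbf 1_{\Omega^-}-\mathbf 1_{\{x_3<0\}}\big)\phi\rd x,\qquad
\mcW(\Gamma):=\int_{\RR^3}\big(\mathbf 1_{\Omega^-}-\mathbf 1_{\{x_3<0\}}\big)\psi\rd x,\\
\mcA(\Gamma):=\lim_{L\to\infty}\big(|\Gamma\cap B_L|-\pi L^2\big).
\end{gather*}
The excess area $\mcA$ is used only for surfaces that are flat outside a ball. It is homogeneous of degree two under dilations, while $\mcV$ and $\mcW$ have degree three. The functional $\mcV$ measures the volume of the ball, and $\mcW$ will fix the radius of the core. For functions on $\Sigma$ we abbreviate $\|f\|:=\|\nabla f\|_{L^2(\Sigma)}$.

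\begin{Lemma}\label{L:Sigma}
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Sigma$ is a smooth connected surface of genus $N-1$, flat outside $B_{2N}$, with quadratic area growth and $|\nabla^j\II|\le C_j\rho^{-1-j}$. For some $c_0>0$ the map $(x,\tau)\mapsto x+\tau\nu(x)$ is a diffeomorphism on $\{|\tau|<c_0\rho(x)\}$, with uniformly bounded differential and inverse differential.
\item With $\Pi:=2N^{-2}\phi^2-2\det\II$ we have
\[
|H-2\phi/N|\le CN^{-1}e^{-\rho/2},\qquad|\Pi|\le Ce^{-\rho/2}.
\]
In the coordinates $s$, $\Pi\to|\II_\mcS|^2$ locally uniformly as $N\to\infty$. Moreover,
\[
\mcA(\Sigma)=4\pi N^2+O(N),\qquad \mcV(\Sigma)=\tfrac43\pi N^3+O(N^2),\qquad \mcW(\Sigma)\asymp N^2.
\]
\item If $f$ is symmetric, then $|f|\le C\rho\|\nabla f\|_\infty$ on $\Sigma$, $|f|\le CN^{-1}|x|\,\|\nabla f\|_\infty$ on the planar sheets, and
\begin{equation}\label{hardy}
\int_\Sigma\rho^{-2}f^2\rd S\le C\|f\|^2.
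\end{equation}
\end{enumerate}
\end{Lemma}

\begin{proof}
The Euclidean metric is
\[
\mathrm ds_1^2+(1+s_1/N)^2\big(\mathrm ds_2^2+\cos^2(s_2/N)\,\mathrm ds_3^2\big).
\]
For $|s_1|,|s_2|\le2\sqrt N$ its coefficients differ from those of $|\mathrm ds|^2$ by $O(\rho/N)$, and their derivatives are $O(1/N)$. For $|s_1|,|s_2|\le\sqrt N$ the surface $\Sigma$ equals $\mcS$ in these coordinates.

Where $|s_2|\ge1$, we solve $F=0$ for $s_1$ and obtain a graph over the sphere. The graph function and its derivatives are $O(e^{-|s_2|})$, and they vanish for $|s_2|\ge2\sqrt N$. Where $|s_1|\ge1$ we obtain an analogous graph over the plane. The cut-off acts only for $\rho\ge\sqrt N/2$, so its contribution to $H$ is $O(N^{-1}e^{-\rho/2})$. Since $\mcS$ is minimal and the two hemispheres have mean curvature $\pm2/N$, the pointwise estimates follow. At distance $\rho$ from the circle, different sheets are at least $c\rho$ apart, which gives the tubular neighborhood.

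Each period changes the area of the union of plane and sphere by $O(1)$. The set $\{|s_2|\le2\}\cap B_{2N}$ has volume $O(N^2)$. This yields the values of $\mcA$, $\mcV$, and $\mcW$. One period of $\mcS$ is a sphere with four punctures, and three of the four sheets of $\Sigma$ are discs. Hence the Euler characteristic is $3-2N$ and the genus is $N-1$.

In (iii) we use that $f$ vanishes on the rays. Each point is joined to a ray by a path in $\Sigma$ of length $O(\rho)$, and of length $O(|x|/N)$ on the planar sheets. Poincar\'e's inequality in each period proves \eqref{hardy} on the core. Poincar\'e's inequality in $\vartheta$ proves it on the planar sheets. On the spherical sheets we apply Hardy's inequality for a hemisphere to $\phi f$.
\end{proof}

If $f$ is symmetric and $|\nabla f|\le2\delta$, then the planar sheets of $\Sigma_f$ lie in $\{|s_2|<1\}$ by (iii). So $\phi$ and $\psi$ vanish on them.

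\subsection{The isoperimetric quotient}
We set
\[
\mcI:=\mcA\,\mcV^{-2/3},\qquad \mcF:=\mcA-\mcI(\Sigma)\mcV^{2/3}=\mcV^{2/3}\big(\mcI-\mcI(\Sigma)\big).
\]
The second variation of $\mcF$ at $\Sigma$ is, to leading order,
\[
Q(f):=\int_\Sigma\Big(|\nabla f|^2-\Pi f^2-\frac2{N^2}\phi^2f^2\Big)\rd S+\frac1{2\pi N^4}\Big(\int_\Sigma\phi f\rd S\Big)^2.
\]
The use of the Gauss map in the next proof goes back to \cite{MR91}.

\begin{Lemma}\label{L:coer}
For all symmetric $f\in C_c^1(\Sigma)$ we have
\[
Q(f)+\frac1N\Big(\int_\Sigma\psi f\rd S\Big)^2\ge c\|f\|^2.
\]
\end{Lemma}

\begin{proof}
Otherwise there are symmetric functions $f_N$, along a sequence $N\to\infty$, with $\|f_N\|^2=N$, for which the left side is at most $o(N)$. We take limits at two scales.

Each period carries Dirichlet energy $1$. By \eqref{hardy}, a subsequence converges weakly in $H^1_{\rm loc}$ on $\mcS':=\mcS/2\pi\mathbb Ze_3$ to a function $f_*$ with $\int\rho^{-2}f_*^2<\infty$. The functions $\omega\mapsto N^{-1/2}(\phi f_N)(N\omega)$ converge, along a further subsequence, weakly in $H^1_{\rm loc}$ on the open hemispheres of $\mathbb S^2$ to a function $g_*$. By \eqref{hardy}, $g_*$ has zero trace on the equator, so $g_*\in H^1(\mathbb S^2)$. The Dirichlet energies $d_1$ of $f_*$ and $d_2$ of $g_*$ come from disjoint regions. Hence $d_1+d_2\le1$.

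The terms without derivatives converge after division by $N$. Locally this follows from Rellich's theorem. The tails are uniformly small by \eqref{hardy}: for $\Pi f^2$ because $\Pi$ decays exponentially, and for the terms with $\phi$ because
\[
N^{-3}\int_{\{\rho\le\kappa N\}}f_N^2\rd S\le C\kappa^2,\qquad \kappa>0.
\]
With $\bar g_*$ denoting the mean of $g_*$, we obtain
\begin{equation}\label{limit}
\begin{aligned}
0\ge(1-d_1-d_2)&+\Big[d_1-\int_{\mcS'}|\II_\mcS|^2f_*^2+\Big(\int_{\mcS'}\psi f_*\Big)^2\Big]\\
&+\Big[d_2-2\int_{\mathbb S^2}(g_*-\bar g_*)^2\Big].
\end{aligned}
\end{equation}

Since $\phi f_N$ is $G_N$-invariant, $g_*$ is axisymmetric and even in $x_3$. It is therefore orthogonal to the linear functions. The next eigenvalue of the sphere is $6$, so the last bracket is at least $2d_2/3$.

The Gauss map of $\mcS'$ is
\[
n=\Big(\tanh s_2,\ \tanh s_1,\ -\frac{\cos s_3}{\cosh s_1\cosh s_2}\Big).
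\]
It is a conformal diffeomorphism onto $\mathbb S^2$ minus four points, and it transforms $|\II_\mcS|^2\rd S$ into twice the area element. Points have zero capacity, so $f_*$ becomes an element of $H^1(\mathbb S^2)$. By symmetry it is odd in $n_1$, and hence has mean zero. Thus $d_1\ge\int|\II_\mcS|^2f_*^2$, with equality only if $f_*$ is linear in $n$, that is, a multiple of $n_1$. Since $\int\psi n_1>0$, the first bracket is positive unless $f_*=0$.

All three terms in \eqref{limit} must therefore vanish. This gives $d_1=d_2=0$ and $d_1+d_2=1$, a contradiction.
\end{proof}

We call $f\in C^2(\Sigma)$ \emph{admissible} if it is symmetric, vanishes outside $B_{2KN}$, and satisfies $|\nabla f|\le2\delta$ and $\mcW(\Sigma_f)=\mcW(\Sigma)$. Such functions obey $\|f\|\le C\delta KN$.

\begin{Proposition}\label{P:exp}
If $f$ is admissible, then $\mcA(\Sigma_f)\asymp N^2$, $\mcV(\Sigma_f)\asymp N^3$, and
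\[
c\|f\|^2-C\le\mcF(\Sigma_f)\le C\|f\|^2+C,\qquad \frac{\mathrm d}{\mathrm d\tau}\Big|_{\tau=1}\mcF(\Sigma_{\tau f})\ge c\|f\|^2-C.
\]
\end{Proposition}

\begin{proof}
Let $\mcA_\tau$, $\mcV_\tau$, $\mcF_\tau$ be the values on $\Sigma_{\tau f}$ for $0\le\tau\le1$, and let primes denote derivatives in $\tau$. We use \eqref{hardy} and $|f|\le C\delta\rho$ throughout. On $\Sigma\cap\operatorname{supp}\phi$ we have $\rho\le CN$, and this set has area $O(N^2)$. Hence $\int|\phi f|\le CN^2\|f\|$ and $\mcV_\tau=\mcV_0(1+O(\delta))$. It follows that
\[
p_\tau:=\tfrac23\mcI(\Sigma)\mcV_\tau^{-1/3}=\frac2N(1+O(\delta)),\qquad p_0=\frac2N+O(N^{-2}).
\]
By Lemma~\ref{L:Sigma}(ii), $\mcF_0=0$ and
\begin{equation}\label{first}
|\mcF_0'|=\Big|\int_\Sigma(H-p_0\phi)f\rd S\Big|\le C\|f\|.
\end{equation}

The area element of $\Sigma_f$ is $\det((I+f\II)^2+\nabla f\otimes\nabla f)^{1/2}\rd S$. This is a smooth function of $(f\II,\nabla f)=O(\delta)$, with Taylor polynomial $1+Hf+f^2\det\II+|\nabla f|^2/2$. Therefore
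\[
\mcA_\tau''=\int_\Sigma\big(|\nabla f|^2+2f^2\det\II\big)\rd S+O(\delta\|f\|^2).
\]
Next,
\[
\mcV_\tau'=\int_\Sigma\phi(x+\tau f\nu)\,f\,\big(1+\tau Hf+\tau^2f^2\det\II\big)\rd S.
\]
Outside the core, $\phi$ is constant along the segments $x+\tau f\nu$. Inside it, $\nabla\phi$ is bounded. Thus
\[
\mcV_\tau'=\int_\Sigma\phi f\rd S+O(\delta N^2\|f\|),\qquad p_\tau\mcV_\tau''=\frac4{N^2}\int_\Sigma\phi^2f^2\rd S+O(\delta\|f\|^2).
\]
Together these formulas give
\[
\mcF_\tau''=\mcA_\tau''-p_\tau\mcV_\tau''+\frac{p_\tau}{3\mcV_\tau}(\mcV_\tau')^2=Q(f)+O(\delta\|f\|^2).
\]

Expanding the constraint $\mcW(\Sigma_f)=\mcW(\Sigma)$ in the same way, we find
\[
\Big|\int_\Sigma\psi f\rd S\Big|\le C\int_{\Sigma\cap\{\rho\le10\}}f^2\rd S\le C\delta N^{1/2}\|f\|.
\]
Lemma~\ref{L:coer} now shows that $\mcF_\tau''\asymp\|f\|^2$. With \eqref{first}, integration in $\tau$ proves the displayed inequalities. Since $\|f\|=o(N)$, they also imply $\mcA_1\asymp N^2$.
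\end{proof}

\subsection{Estimates for the dissipation}
Let $f$ be admissible and $\Gamma=\Sigma_f$. Define
\[
Z_f(x+\tau\nu(x)):=\chi\Big(\frac{4\tau}{c_0\rho(x)}\Big)f(x)\nu(x)
\]
in the tubular neighborhood, and $Z_f:=0$ elsewhere. This field is equivariant, meaning $Z_f(gx)=gZ_f(x)$ for $g\in G_N$. It is supported in $B_{3KN}$ and equals $f(x)\nu(x)$ at the point $x+f(x)\nu(x)$ of $\Gamma$. By Lemma~\ref{L:Sigma},
\begin{equation}\label{Zf}
\|\nabla Z_f\|_\infty\le C\delta,\qquad\|\nabla Z_f\|_2^2\le C\int_\Sigma\rho\big(|\nabla f|^2+\rho^{-2}f^2\big)\rd S\le CKN\|f\|^2.
\end{equation}
So $\Phi:=\mathrm{id}+Z_f$ is a bi-Lipschitz map close to the identity which takes $\Sigma$ to $\Gamma$. We cut each fluid into an inner and an outer chamber:
\[
U^\pm:=\Phi\big(\{\pm F>0,\ \mp s_2>s_1\}\big),\qquad \widetilde U^\pm:=(\Omega^\pm\cap B_{4KN})\setminus\overline{U^\pm}.
\]
The chambers $U^-$ and $U^+$ are close to the upper and the lower half of $B_N$, and $|U^\pm|\asymp N^3$. Each is separated from $\widetilde U^\pm$ by $N$ discs in the core, which span the openings.

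\begin{Lemma}\label{L:leak}
Every solenoidal $w\in\dot H^1$ satisfies
\[
\Big|\int_\Gamma\phi\,w\cdot\nu\rd S\Big|\le CN^{5/6}\|\nabla w\|_2.
\]
\end{Lemma}

\begin{proof}
On $\Gamma$, the function $\mathbf 1_{\partial U^-}-\mathbf 1_{\partial U^+}$ equals $\phi$ outside $\{\rho\le11\}$. We apply the divergence theorem in $U^-$ and in $U^+$. It bounds the left side by the integral of $|w|$ over the $2N$ discs and over $\Gamma\cap\{\rho\le11\}$. By the trace inequality in each period, this is at most
\[
C\int_{\{\rho\le12\}}(|w|+|\nabla w|)\rd x\le C\big(N^{5/6}\|w\|_6+N^{1/2}\|\nabla w\|_2\big).
\]
Sobolev's inequality completes the proof.
\end{proof}

A bounded domain $U$ is a John domain with constant $J$ if every point is joined to a fixed center by a path $\gamma$, parametrized by arc length from that point, with $\dist(\gamma(s),\partial U)\ge s/J$. On such a domain, every $g\in L^2(U)$ with mean zero is the divergence of a field $w\in H^1_0(U)^3$ with $\|\nabla w\|_2\le C(J)\|g\|_2$, see \cite{ADM06,DRS10}.

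\begin{Lemma}\label{L:sol}
Let $Z\in H_0^1(B_{4KN})^3$ be equivariant and set $m(Z):=\int_{U^-}\vdiv Z\rd x$. There is a solenoidal $w\in H^1_0(B_{4KN})^3$ with $w=Z$ on $\Gamma$ and
\[
\|\nabla w\|_2\le C\big(\|\nabla Z\|_2+N^{-1/2}|m(Z)|\big).
\]
\end{Lemma}

\begin{proof}
The four chambers are John domains with a constant independent of $N$. It suffices to see this for $f=0$. The chambers are uniformly Lipschitz at unit scale, because the planes $s_1=\pm s_2$ are mirror planes of $\mcS$ and so meet it orthogonally. A point near a sheet is moved away from it to depth $c\rho$, and a point of the core is moved to unit depth. The path then follows the bisector of the corresponding quadrant of the $(s_1,s_2)$-plane to depth $cN$. From there it continues to the center of a half-ball or of a half-shell.

The half-turn exchanges the fluids. Hence the integrals of $\vdiv Z$ over $\Omega^+$ and $\Omega^-$ are equal, and both vanish. The ball of radius $1/2$ about the point $s=(0,0,\pi/2)$ and its $N$ rotated copies lie in $\Omega^-$, one in each opening. In each of them we choose a compactly supported field with bounded gradient and flux $1$ out of $U^-$. The average $e$ of these $N$ fields satisfies $m(e)=1$ and $\|\nabla e\|_2\le CN^{-1/2}$.

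The divergence of $Z-m(Z)e$ has mean zero on $U^-$ and on $\widetilde U^-$. We remove it by fields in $H^1_0(U^-)^3$ and $H^1_0(\widetilde U^-)^3$. The same construction applies in $\Omega^+$.
\end{proof}

The next result contains the two facts on which the blow-up rests. The dissipation never vanishes, and when it is small the surface is close to $\Sigma$.

\begin{Proposition}\label{P:diss}
If $f$ is admissible and $\mcD=\mcD(\Sigma_f)$, then
\[
\mcD\ge c/N\qquad\text{and}\qquad\|f\|^2\le CK^4N\big(\mcD+N^{-1/3}\big).
\]
\end{Proposition}

\begin{proof}
Let $X(x):=\chi(|x|/(2KN))\,x$. Then $\|\nabla X\|_2\le C(KN)^{3/2}$ and $m(X)=3|U^-|\asymp N^3$. By homogeneity,
\begin{equation}\label{euler}
\int_\Gamma HX\cdot\nu\rd S=2\mcA(\Gamma),\qquad\int_\Gamma\phi X\cdot\nu\rd S=3\mcV(\Gamma).
\end{equation}
Lemma~\ref{L:sol} with $Z=X$ gives a field with $\|\nabla w\|_2\le CN^{5/2}$. Then \eqref{weak} yields $cN^2\le2\mcA(\Gamma)\le CN^{5/2}\mcD^{1/2}$, which is the first claim.

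For the second claim take $Z:=Z_f-\beta X$ with $\beta:=m(Z_f)/m(X)$, so that $m(Z)=0$. By \eqref{Zf},
\[
|\beta|\le CN^{-3/2}\|\nabla Z_f\|_2\le CK^{1/2}N^{-1}\|f\|\le C\delta K^{3/2}=o(1).
\]
The field $w$ from Lemma~\ref{L:sol} thus satisfies
\[
\|\nabla w\|_2\le CK^{3/2}\|\nabla Z_f\|_2\le CK^2N^{1/2}\|f\|.
\]
Let $p:=\frac23\mcI(\Sigma)\mcV(\Gamma)^{-1/3}\asymp1/N$. By \eqref{euler} and Proposition~\ref{P:exp},
\[
\int_\Gamma(H-p\phi)\,w\cdot\nu\rd S=\frac{\mathrm d}{\mathrm d\tau}\Big|_{\tau=1}\mcF(\Sigma_{\tau f})-2\beta\mcF(\Gamma)\ge c\|f\|^2-C.
\]
By \eqref{weak} and Lemma~\ref{L:leak}, the left side is at most $(\mcD^{1/2}+CN^{-1/6})\|\nabla w\|_2$. Young's inequality finishes the proof.
\end{proof}

\section{The evolution problem}\label{S:3}

\subsection{Local well-posedness and the trapping region}\label{S:31}
Fix $\alpha:=2/3$ and write $\langle x\rangle:=(1+|x|^2)^{1/2}$. Let $S$ be a smooth connected embedded surface which equals $\{x_3=0\}$ outside a ball. For $j=0,1$ let $E_j$ be the closure of $C_c^\infty(S)$ in the norm $\|\langle x\rangle^\alpha f\|_{C^{j+\alpha}(S)}$. Let $\mathcal O\subset E_1$ be the open set of functions whose normal graphs lie in a fixed tubular neighborhood of $S$, of width bounded from below.

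For $\Gamma(t)=S_{f(t)}$, problem \eqref{STOKES} becomes
\begin{equation}\label{evol}
\frac{\mathrm df}{\mathrm dt}=\Psi(f),\qquad\Psi(f)(x):=\frac{(v_{S_f}\cdot\nu_{S_f})(x+f(x)\nu_S(x))}{\nu_S(x)\cdot\nu_{S_f}(x+f(x)\nu_S(x))}.
\end{equation}
A \emph{solution} is a family $\Gamma(t)$ which, near each time and for some $S$, is given by a solution of \eqref{evol} that is continuous in $\mathcal O$ and continuously differentiable in $E_0$. The following result is proved in Appendix~\ref{S:A}.

\begin{Proposition}\label{P:LWP}
Each $\Gamma_0=S_{f_0}$ with $f_0\in\mathcal O$ generates a unique maximal solution. If a solution on $[0,T)$ has the form $S_{f(t)}$ for $t$ near $T$, and $f(t)$ converges in $\mathcal O$ as $t\to T$, then it extends beyond $T$.
\end{Proposition}

From now on $\Gamma(t)$ is the solution in Theorem~\ref{T:main}. By uniqueness it is $G_N$-invariant. We define
\[
\lambda(t):=\Big(\frac{\mcW(\Gamma(t))}{\mcW(\Sigma)}\Big)^{1/3},\qquad R(t):=N\lambda(t),\qquad\ell(x,t):=\delta\lambda(t)\rho\big(x/\lambda(t)\big),
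\]
and
\[
M(t):=\sup\Big\{\ell(x,t)^\alpha\frac{|\nu(x)-\nu(y)|}{|x-y|^\alpha}\,:\,x,y\in\Gamma(t),\ 0<|x-y|\le\ell(x,t)\Big\}.
\]
Let $\ve_0$ be a small absolute constant, fixed in Lemma~\ref{L:reg}. Let $[0,T_*)$ be the largest interval in $[0,T_+)$ on which $\lambda>0$ and
\begin{equation}\label{boot}
\Gamma(t)=\lambda(t)\Sigma_{f(t)},\qquad|\nabla f(t)|\le\delta,\qquad M(t)\le\ve_0.
\end{equation}
The quantities in \eqref{boot} are continuous in time, because the weight in $E_1$ compensates for the growth of $\ell^\alpha$. We take $\ve_N$ so small that $\Gamma_0$ satisfies the curvature bounds of Lemma~\ref{L:Sigma}(i) for $j=0,1$ and the initial conditions required below. Then $M(0)\le C\delta$ and $T_*>0$.

In Sections~\ref{S:32}--\ref{S:34} we assume $t<T_*$. The surfaces $\Gamma(t)$ then have quadratic area growth, uniformly in $t$ and $N$.

\subsection{Regularity of the interface}\label{S:32}

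\begin{Lemma}\label{L:speed}
We have $|v|\le C\log N$ on $\Gamma(t)$, and $|R'|\le C\log N$.
\end{Lemma}

\begin{proof}
Let $x\in\Gamma(t)$ and $r:=2(|x|+R)$. The ball $B_{\ell(x)}(x)$ contributes $O(1)$ to \eqref{vel}, because the kernel is odd on the tangent plane and $M\le\ve_0$. The rest of $B_r$ contributes $O(\log(r/\ell))=O(\log N)$ by quadratic area growth. The field of $\Gamma\setminus B_r$ vanishes at the origin, so it is $O(1)$ at $x$ by \eqref{far}.

Finally,
\[
3\lambda^2\lambda'\,\mcW(\Sigma)=\int_\Gamma\psi\,v\cdot\nu\rd S=O(N\lambda^2\log N),
\]
and $\mcW(\Sigma)\asymp N^2$.
\end{proof}

\begin{Lemma}\label{L:reg}
If $\ve_0$ is small, then $M(t)\le\ve_0/2$. Moreover, near each of its points $x$ and in units of $\ell(x,t)$, the surface $\Gamma(t)$ is a graph over the unit disc with $C^{7/3}$-norm at most $C$. In particular $|\II|\le C/\ell$.
\end{Lemma}

\begin{proof}
Let $x_0\in\Gamma(t_0)$ and $\ell_0:=\ell(x_0,t_0)$. By Peano's theorem there is a path $\xi(t)\in\Gamma(t)$ with $\xi'=v(\xi,t)$ and $\xi(t_0)=x_0$. We consider it for $\max\{t_0-\ell_0,0\}\le t\le t_0$. By Lemma~\ref{L:speed}, $\xi$ and $R$ vary by $O(\ell_0\log N)$ on this interval.

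The function $\lambda\rho(x/\lambda)$ is uniformly Lipschitz in $(x,R)$. Hence $\ell\asymp\ell_0$ on the balls of radius $\delta^{-1/2}\ell_0$ about $\xi(t)$. The normal of $\lambda\Sigma$ at the point nearest to $x$ has derivatives $O(\delta/\ell)$ with respect to $(x,R)$; here we use that $\lambda\Sigma$ is flat for $|x|\ge2R$. By \eqref{boot}, in these balls $\Gamma(t)$ is therefore a graph over a fixed plane with slope $O(\delta^{1/2})$.

After dividing lengths and times by $\ell_0$, Lemma~\ref{L:interior} applies with $\eta=C\delta^{1/2}$ and $\ve=C\ve_0$. It gives the $C^{7/3}$-bound and $M(t_0)\le C(\ve_0^2+\delta^{1/4})$. We fix $\ve_0$ small and then take $N$ large.
\end{proof}

\subsection{The far field}\label{S:33}
For $r:=|x'|\ge2R(t)$, the interface is the graph of $h(x',t):=\lambda f(x'/\lambda,t)$. This region remembers all earlier stages of the collapse, and we must show that they do not disturb the later ones. The symmetry forces $h$ to oscillate rapidly in $\vartheta$, which enhances the damping. The lower bound used for this is in the spirit of \cite{CV12}.

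\begin{Lemma}\label{L:farfield}
For $r\ge KR/3$ we have
\[
|h|\le CN^{-100}r\qquad\text{and}\qquad|\nabla h|+r|\nabla^2h|\le N^{-12}.
\]
\end{Lemma}

\begin{proof}
Put $n:=20000$, so that $K^{-n}=N^{-100}$, and let
\[
b(r,t):=r\big((R/r)^n+K^{-n}\big).
\]
We claim that $|h|<b$ for $r\ge2R$. This holds at $t=0$ if $\ve_N$ is small, and it holds for large $r$ on compact time intervals. It also holds for $2R\le r\le16R$, where $|h|\le C\delta r/N$ by Lemma~\ref{L:Sigma}(iii).

If the claim fails, there is a first time of contact, at a point with $r>16R$. By symmetry we may assume $h=b$ there. Then $\nabla h=\nabla b$ and $\partial_th\ge\partial_tb$. Below, $b$ without argument denotes the value at this point. Since $(R/r)^{n-1}\le Kb/r$, Lemma~\ref{L:speed} gives
\begin{equation}\label{bt}
\partial_th\ge-CK(\log N)\,b/r.
\end{equation}
On the other hand, $\partial_th=v\cdot(-\nabla h,1)$. We split $\Gamma$ into the graph $P$ over the annulus $A:=\{r/2<|y'|<2r\}$ and its complement $P'$.

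On $A$ we have $b(y')\asymp b$ and $|\nabla^jb|\le Cb/r^j$ for $j=1,2$. The numerator in \eqref{graph} therefore equals
\[
(b-h)(y')+O\big(b\,r^{-2}|x'-y'|^2\big),
\]
where $b-h\ge0$. Consider the set of points $y'$ whose radius differs from $r$ by at most $r/N$ and whose angle differs from that of $x'$ by at most $2\pi/N$. Its area is comparable to $r^2/N^2$. By \eqref{rotref}, $h\le0$ on at least half of it. Hence
\[
v_P\cdot(-\nabla h,1)\le-c\int_A\frac{(b-h)(y')}{|x'-y'|^3}\rd y'+C\frac br\le-cN\frac br+C\frac br.
\]

Near the horizontal circle of radius $r$ we have $|\nabla^jv_{P'}|\le C_jr^{-j}$ for all $j\ge0$. For $j\ge1$ this is \eqref{far}. For $j=0$ we use that the inner part of $P'$ has area $O(r^2)$ and that the field of the outer part vanishes at the origin. Let $a(\vartheta)$ be the third component of $v_{P'}$ on this circle. By \eqref{rotref}, $a(\vartheta+\pi/N)=-a(\vartheta)$. So the difference of $a$ of order $100$ with step $\pi/N$ equals $2^{100}a$. Since $|a^{(100)}|\le C$, we obtain $|a|\le CN^{-100}\le Cb/r$. Consequently, at the contact point,
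\[
\big|v_{P'}\cdot(-\nabla h,1)\big|\le|a|+C|h|/r+C|\nabla h|\le Cb/r.
\]

Altogether $\partial_th\le-cNb/r$, which contradicts \eqref{bt}. This proves the claim, and hence $|h|\le CN^{-100}r$ for $r\ge KR/4$.

In units of $\ell\asymp\delta r$, the function $h$ has supremum at most $N^{-99}$ and, by Lemma~\ref{L:reg}, bounded $C^{7/3}$-norm. By interpolation its $C^2$-norm in these units is $O(N^{-14})$. This gives the derivative bounds.
\end{proof}

\subsection{The energy estimates}\label{S:34}
We remove the far field by setting
\[
f^\sharp:=\chi\big(|x|/(KN)\big)f,\qquad\Gamma^\sharp(t):=\lambda(t)\Sigma_{f^\sharp(t)}.
\]
The function $f^\sharp$ is admissible, by \eqref{boot}, Lemma~\ref{L:reg}, and the definition of $\lambda$. We write $\mcA(t)$, $\mcV(t)$, $\mcI(t)$ for the values of these functionals on $\Gamma^\sharp(t)$.

\begin{Lemma}\label{L:energy}
We have
\[
\mcA'(t)\le-c\lambda(t)/N\qquad\text{and}\qquad|\nabla f(t)|\le N^{-1/20}.
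\]
\end{Lemma}

\begin{proof}
Fix a time. By scaling we may assume that $\lambda=1$ at this time. Let $v^\sharp:=v_{\Gamma^\sharp}$ and $\mcD:=\mcD(\Gamma^\sharp)$, and let $V^\sharp$ be the normal velocity of $\Gamma^\sharp$. Locally the surfaces are continuous in time with values in $C^2$, by Lemma~\ref{L:reg} and interpolation. Hence
\[
\mcA'=\int_{\Gamma^\sharp}HV^\sharp\rd S,\qquad\mcV'=\int_{\Gamma^\sharp}\phi V^\sharp\rd S.
\]

We first replace $V^\sharp$ by $v^\sharp\cdot\nu$. In $B_{KN/2}$ we have $V^\sharp=v\cdot\nu$ and $|H|\le C/\delta$. The field $v-v^\sharp$ is generated by two graphs over $\{|y'|\ge KN\}$ with slopes $O(N^{-12})$. Subtracting the two integrands shows that its gradient in $B_{KN/2}$ is $O(N^{-12}/(KN))$. It vanishes at the origin, so $|v-v^\sharp|\le CN^{-12}$ in this ball.

Outside this ball $\phi=0$ and $|H|\le CN^{-12}$ on $\Gamma^\sharp$, and $H=0$ outside $B_{2KN}$. Moreover, $|V^\sharp|+|v^\sharp|\le C\log N$ by Lemma~\ref{L:speed}, whose proof applies to $\Gamma^\sharp$ as well. Using \eqref{weak} and Lemma~\ref{L:leak}, we arrive at
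\begin{equation}\label{AV}
\mcA'=-\mcD+O(N^{-9}),\qquad|\mcV'|\le CN^{5/6}\mcD^{1/2}+N^{-9}.
\end{equation}
Since $\mcD\ge c/N$ by Proposition~\ref{P:diss}, the first claim follows.

As $\mcA/\mcV\le C/N$, \eqref{AV} also gives
\[
\mcV^{2/3}\mcI'=\mcA'-\frac{2\mcA}{3\mcV}\mcV'\le-\frac12\mcD+CN^{-1/3}.
\]
So $\mcI'<0$ unless $\mcD\le CN^{-1/3}$. In the latter case Propositions~\ref{P:diss} and~\ref{P:exp} yield $\mcF(\Gamma^\sharp)\le CK^4N^{2/3}$, and therefore
\begin{equation}\label{trap}
\mcI(t)-\mcI(\Sigma)\le C_1K^4N^{-4/3}
\end{equation}
with a fixed constant $C_1$. This inequality is scale invariant and holds at $t=0$ if $\ve_N$ is small. Since $\mcI$ decreases whenever \eqref{trap} fails, \eqref{trap} holds on $[0,T_*)$. By Proposition~\ref{P:exp},
\[
\|f^\sharp\|^2\le CK^4N^{2/3}\le N^{3/4}.
\]

Now let $x\in\Sigma\cap B_{KN/2}$, and put $a:=|\nabla f(x)|$ and $\rho:=\rho(x)$. By Lemma~\ref{L:reg}, $|\nabla^2f|\le C/(\delta\rho)$ near $x$. Hence $|\nabla f|\ge a/2$ on a disc of radius $ca\delta\rho$ in $\Sigma$. Among the rotated copies of this disc, at least $c\max\{1,N/\rho\}$ are pairwise disjoint. Therefore
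\[
ca^4\delta^2N\le\|f^\sharp\|^2\le N^{3/4},
\]
which gives $a\le N^{-1/20}$. For $|x|\ge KN/2$ we use Lemma~\ref{L:farfield}.
\end{proof}

\subsection{Proof of the main results}\label{S:35}

\begin{proof}[Proof of Theorem~\ref{T:main}]
By Proposition~\ref{P:exp}, $\mcA(t)\asymp N^2\lambda(t)^2$. Lemma~\ref{L:energy} then gives $(\mcA^{1/2})'\le-cN^{-2}$. Hence
\begin{equation}\label{time}
T_*\le CN^3\qquad\text{and}\qquad\lambda(t)\ge cN^{-3}(T_*-t).
\end{equation}
By Lemma~\ref{L:speed}, $\lambda$ has a limit $\lambda_*$ at $T_*$.

Suppose that $\lambda_*>0$. We show that the solution extends beyond $T_*$. In this step constants may depend on $N$ and $\inf\lambda$. For large $r$ we have $|\nabla^2h|\le C/r$ by Lemma~\ref{L:farfield}, and $|h|\le C$ by Lemma~\ref{L:speed}.

Assume that $|h|\le Cr^{-a}$ for some $a\in[0,1)$, and put $d:=r^{(1-a)/2}$. Interpolation gives $|\nabla h|\le Cr^{-(1+a)/2}$. By \eqref{graph}, the graph over $\{|y'-x'|\le d\}$ contributes $O(d/r)$ to $\partial_th$. The rest of the surface generates a field whose third component is $O(r^{-a}/d)$ by \eqref{vel}. Its horizontal components are $O(\log r)$, as in Lemma~\ref{L:speed}. Thus
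\[
|\partial_th|\le Cr^{-(1+a)/2}\log r.
\]
Since $f_0$ has compact support, the same bound holds for $h$. We apply this first with $a=0$ and then with $a=0.4$, and obtain
\[
|h|+|\nabla h|+|\nabla^2h|\le Cr^{-0.69}.
\]

For $t$ near $T_*$, the interface is a normal graph over $\lambda_*\Sigma$, well inside the tubular neighborhood. By the last estimate and Lemma~\ref{L:reg}, the graph functions form a relatively compact subset of $\mathcal O$. They converge uniformly by Lemma~\ref{L:speed}, hence in $\mathcal O$. Proposition~\ref{P:LWP} gives $T_+>T_*$. By Lemmas~\ref{L:reg} and~\ref{L:energy}, the inequalities in \eqref{boot} are strict at $T_*$. They persist for a short time, which contradicts the definition of $T_*$.

Therefore $\lambda_*=0$, and Lemma~\ref{L:speed} gives $\lambda(t)\le C(T_*-t)$. Along each ray contained in $\Gamma(t)$, the normal turns from nearly $-e_3$ to nearly $e_3$ within a distance $O(\lambda)$. So the solution cannot be continued to $T_*$, that is $T_+=T_*$, and $\max|\II|\ge c/\lambda$. Lemma~\ref{L:reg} gives $\max|\II|\le C/(\delta\lambda)$. Together with \eqref{time} and Lemma~\ref{L:energy}, this proves (i) and (ii).

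For $x'\ne0$, the height $h(x',t)$ is defined for $t$ near $T_+$, and $|\partial_th|\le C\log N$. Hence it has a limit $h_*(x')$. The convergence holds in $C^2_{\rm loc}(\RR^2\setminus\{0\})$ by Lemma~\ref{L:reg}. By Lemma~\ref{L:farfield}, $|\nabla h_*|\le N^{-12}$ and $h_*(x')\to0$ as $x'\to0$. The part of $\Gamma(t)$ not described by $h$ lies in $B_{3R(t)}$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:small}]
Fix a large $N$ and take $\Gamma_0=\kappa\Sigma$. This surface is flat outside $B_{2\kappa N}$ and has excess area $\kappa^2\mcA(\Sigma)$. Its lifespan is at most $C\kappa\mu N^3/\sigma$. Now let $\kappa\to0$.
\end{proof}

\appendix
\section{The singular integral operator and the local theory}\label{S:A}

We denote discs in $\RR^2$ centered at the origin by $\DD_r$. The results of this appendix involve no symmetry.

\subsection{Nearly flat surfaces}
Let $X_0:\RR^2\to\RR^3$ be linear and injective. Let $n$ be a unit normal to its range and $\Lambda$ the square root of the Laplacian of the induced metric. For small $Y\in C^{1+\alpha}(\RR^2,\RR^3)$ supported in $\DD_9$, put $X:=X_0+Y$ and $U(Y):=v_{X(\RR^2)}\circ X$. The next lemma holds for every $\alpha\in(0,1)$.

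\begin{Lemma}\label{L:U}
The map $U$ is analytic near $0$ with values in $C^\alpha$. It satisfies $U(0)=0$ and $\partial U(0)[Y]=-\frac14\Lambda(Y\cdot n)\,n$. For $\theta\in C_c^\infty(\RR^2)$ and small $Y$,
\begin{equation}\label{comm}
\big\|\theta\,\partial U(Y)[Z]-\partial U(Y)[\theta Z]\big\|_{C^\alpha}\le C_\theta\|Z\|_{C^1}.
\end{equation}
\end{Lemma}

\begin{proof}
Write $\delta_zY:=Y(\xi)-Y(\xi-z)$. The integrand of $U(Y)(\xi)$ is $|z|^{-2}$ times an analytic function of $\delta_zX/|z|$ and $\nabla X(\xi-z)$, which is odd in the first argument. Expanding at $Y=0$ gives a series of terms
\begin{equation}\label{multi}
B(\xi)=\PV\int_{\RR^2}\frac{a(z/|z|)}{|z|^2}\Big(\prod_{i=1}^j\frac{\delta_zY_i}{|z|}\Big)g(\xi-z)\rd z.
\end{equation}
Here the $Y_i$ are components of $Y$, the function $g$ is a product of first derivatives of $Y$, and $a(-\omega)=(-1)^{j+1}a(\omega)$. The norms $\|a\|_{C^1}$ grow at most geometrically with the degree. Analyticity therefore follows from
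\[
\|B\|_{C^\alpha}\le C^{j+1}\|a\|_{C^1}\|g\|_{C^\alpha}\prod_{i=1}^j\|Y_i\|_{C^{1+\alpha}}.
\]

To prove this, denote the integrand by $k(\xi,\zeta)$ with $\zeta=\xi-z$. Replace $Y_i$ by its linearization at a point $\xi_0$, and $g$ by $g(\xi_0)$. The resulting kernel $k_0(\xi-\zeta)$ is odd and homogeneous of degree $-2$, so its principal value integral vanishes. At $\xi=\xi_0$ we have $k-k_0=O(|z|^{\alpha-2})$, which bounds $B$; for large $z$ we use the compact support.

Now let $d:=|\xi_1-\xi_0|$. The disc $|\zeta-\xi_0|\le2d$ contributes $O(d^\alpha)$ to $\PV\int(k-k_0)\rd\zeta$ at both points. At $\xi_1$ this follows by inserting the kernel frozen at $\xi_1$, which is odd and whose coefficients differ from those of $k_0$ by $O(d^\alpha)$. Outside the disc, $\nabla_\xi(k-k_0)=O(|\zeta-\xi_0|^{\alpha-3})$ for $\xi$ between $\xi_0$ and $\xi_1$. This also contributes $O(d^\alpha)$.

Tangential variations do not change the plane, and normal variations change the tangential velocity only at second order. So $\partial U(0)$ can be read off from \eqref{graph}.

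For \eqref{comm} we use the identities
\begin{align*}
\theta(\xi)\delta_zZ-\delta_z(\theta Z)&=-Z(\xi-z)\,\delta_z\theta,\\
\theta(\xi)\nabla Z(\xi-z)-\nabla(\theta Z)(\xi-z)&=\delta_z\theta\,\nabla Z(\xi-z)-(Z\nabla\theta)(\xi-z).
\end{align*}
The terms containing $Z(\xi-z)$ are of the form \eqref{multi}. The remaining term applies to $\nabla Z$ a kernel of size $O(|z|^{-1})$ with $\xi$-gradient $O(|z|^{-2})$. Such a kernel maps bounded functions with fixed compact support to $C^\alpha$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:LWP}]
We follow the scheme of \cite[Section~3]{BM25}. Fix $f\in\mathcal O$. Cover $S$ by the exterior of a large ball and finitely many small patches, and choose a subordinate partition of unity.

\emph{Smoothness of $\Psi$.} In a patch of size $r$, after rescaling, the map $x\mapsto x+f\nu$ differs from an affine map by $O(r^\alpha)$ in $C^{1+\alpha}$. So Lemma~\ref{L:U} applies to the contribution of that patch. Parts of the surface at positive distance from the point of evaluation contribute integrals with smooth kernels.

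On the exterior part, $f$ is small in $E_1$ and we use \eqref{graph}. The region $|x'-y'|\le1$ is treated as in Lemma~\ref{L:U}, the weight being essentially constant on unit discs. In the region $|x'-y'|\ge1$, the kernel $|x'-y'|^{-3}$ preserves the weight $\langle x\rangle^{\alpha}$. The term containing $\nabla f(x')$ carries the weight in this factor. Its coefficient is bounded in $C^\alpha$, because the constant part of $k$ integrates to zero and $k-1$ decays. The compact part of the surface contributes $O(|x|^{-2})$ at infinity. Hence $\Psi\in C^\infty(\mathcal O,E_0)$.

\emph{The derivative.} By Lemma~\ref{L:U}, in each patch $\partial\Psi(f)$ is the sum of three operators. The first is $-\frac14\Lambda+a\cdot\nabla$ with constant coefficients, where $a$ comes from differentiating the normal in \eqref{evol}. The second has arbitrarily small norm from $C^{1+\alpha}$ to $C^\alpha$ if the patches are small. The third is of lower order, that is, bounded from $C^{1+\alpha/2}$ to $C^\alpha$. The same holds on the exterior part, with $a=0$ and weighted norms, if the ball is large.

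By the Fourier multiplier theorem in H\"older spaces, the constant coefficient operators $A$ satisfy
\[
|\lambda|\,\|u\|_{C^\alpha}+\|u\|_{C^{1+\alpha}}\le C\|(\lambda-A)u\|_{C^\alpha},\qquad\operatorname{Re}\lambda\ge1,
\]
and $\lambda-A$ is invertible. Commutators with the weight and, by \eqref{comm}, with the partition of unity are of lower order. Pasting the local resolvents therefore gives, for large $\operatorname{Re}\lambda$, a left and a right inverse of $\lambda-\partial\Psi(f)$ up to errors of norm less than $1/2$. Thus $\partial\Psi(f)$, with domain $E_1$, generates an analytic semigroup on $E_0$.

\emph{Conclusion.} For a smooth map $\Psi:\mathcal O\to E_0$ with this property and $E_1$ dense in $E_0$, \cite[Theorem~8.1.1]{Lu95} provides a local solution in $C([0,T],\mathcal O)\cap C^1([0,T],E_0)$. It also gives uniqueness among solutions that are H\"older continuous in time with values in $E_1$. The arguments above remain valid if the H\"older exponent is lowered and the weight is kept. By interpolation, every solution is H\"older continuous in time in such a larger space. This proves uniqueness. The continuation statement follows by restarting from the limit.
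\end{proof}

\subsection{An interior estimate}
We use the Schauder estimate
\begin{equation}\label{schauder}
\sup_{t\in J}\|u(t)\|_{C^{1+\alpha}}\le C\Big(\|u(\min J)\|_{C^{1+\alpha}}+\sup_{t\in J}\big\|(\partial_t+\tfrac14\Lambda)u(t)\big\|_{C^\alpha}\Big)
\end{equation}
on $\RR^2$, for intervals $J$ of length at most one. It follows from Duhamel's formula, since $e^{-t\Lambda/4}$ damps the $j$-th dyadic block by the factor $Ce^{-c2^jt}$.

\begin{Lemma}\label{L:interior}
Let $\Gamma(t)$, $t\in J:=[t_0-\tau,t_0]$, be a solution with quadratic area growth, where $\tau\le1$. Let $\xi(t)\in\Gamma(t)$ satisfy $\xi'=v(\xi,t)$. Assume that $(\Gamma(t)-\xi(t))\cap B_{1/\eta}$ is the graph of a function $h(t)$ over a fixed plane, with
\[
|\nabla h|\le\eta,\qquad[\nabla h]_{C^\alpha(\DD_8)}\le\ve.
\]
If $\tau<1$, assume also that $\|h(t_0-\tau)\|_{C^3(\DD_8)}\le\eta$. Then, for small $\eta$ and $\ve$,
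\[
[\nabla h(t_0)]_{C^\alpha(\DD_1)}\le C(\ve^2+\eta^{1/2}),\qquad\|h(t_0)\|_{C^{7/3}(\DD_1)}\le C.
\]
The constant and the smallness depend only on the area growth constant.
\end{Lemma}

\begin{proof}
We use coordinates centered at $\xi(t)$, so that $h(0,t)=0$. Let $g:=\chi(|\cdot|/4)h$. Then $\|g\|_{C^1}\le C\eta$ and $\|g\|_{C^{1+\alpha}}\le C(\ve+\eta)$. Write $U(g)$ for $U(ge_3)$, and let $w$ be $v_\Gamma$ minus the field of the entire graph of $g$.

The two surfaces agree over $\DD_4$, and both are graphs of slope $O(\eta)$ in $B_{1/\eta}$. Subtracting the integrands there and using \eqref{far} outside, we find $|\nabla w|+|\nabla^2w|\le C\eta$ near the graph over $\DD_3$. Since $\xi'=U(g)(0)+w(0)$, the function $g$ solves
\begin{equation}\label{loc}
(\partial_t+\tfrac14\Lambda)g=\mathcal N(g)+a\cdot(-\nabla g,1)\qquad\text{in }\DD_3,
\end{equation}
where
\[
\mathcal N(g):=U(g)\cdot(-\nabla g,1)+\tfrac14\Lambda g,\qquad a:=w(\cdot,g)-w(0)-U(g)(0).
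\]
By Lemma~\ref{L:U}, $\mathcal N$ is analytic and vanishes to second order at $0$. The same lemma with exponent $\alpha/2$, together with interpolation, gives $|U(g)(0)|\le C\eta^{1/2}$. Hence
\[
\|\mathcal N(g)\|_{C^\alpha}\le C(\ve+\eta)^2,\qquad\|a\|_{C^{1+\alpha}(\DD_3)}\le C\eta^{1/2}.
\]
Let $\theta$ be a smooth cut-off supported in $\DD_{5/2}$ which equals $1$ on $\DD_2$ at time $t_0$. If $\tau=1$ we let it vanish at $t_0-1$, and otherwise we take it independent of time. We apply \eqref{schauder} to $\theta g$. The terms $g\,\partial_t\theta$ and $[\Lambda,\theta]g$ are $O(\|g\|_{C^1})$ in $C^\alpha$. This proves the first estimate.

For $0<|e|\le1/2$ put $u:=|e|^{-\alpha}(g(\cdot+e)-g)$. Then $\|u\|_{C^1}\le C$. Since $\mathcal N$ commutes with translations, \eqref{loc} gives
\[
(\partial_t+\tfrac14\Lambda)u=Lu+u_1\quad\text{in }\DD_{5/2},\qquad Lu:=\int_0^1\partial\mathcal N(g+s|e|^\alpha u)[u]\rd s-a\cdot(\nabla u,0),
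\]
where $\|u_1\|_{C^\alpha}\le C$. The operator $L$ has norm $O(\ve+\eta^{1/2})$ from $C^{1+\alpha}$ to $C^\alpha$. By \eqref{comm}, $\|\theta Lu-L(\theta u)\|_{C^\alpha}\le C$. So \eqref{schauder} yields
\[
\sup_J\|\theta u\|_{C^{1+\alpha}}\le C+C(\ve+\eta^{1/2})\sup_J\|\theta u\|_{C^{1+\alpha}}.
\]
The supremum is finite for fixed $e$, and the last term can be absorbed. Thus the second differences of $\nabla h(t_0)$ with step $e$ are $O(|e|^{2\alpha})$ on $\DD_{3/2}$. As $2\alpha=4/3$, this is the second estimate.
\end{proof}

\end{document}
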